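\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{predl}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathbb K}
\renewcommand{\P}{\mathbb P}
\renewcommand{\AA}{\mathcal A}
\newcommand{\BB}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\GG}{\mathcal G}
\newcommand{\KK}{\mathcal K}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\QQ}{\mathcal Q}
\newcommand{\RR}{\mathcal R}
\newcommand{\TT}{\mathcal T}
\renewcommand{\O}{\mathcal O}
\newcommand{\ra}{\rightarrow}
\newcommand{\sh}[1]{\langle #1\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\REnd}{REnd}
\DeclareMathOperator{\Pic}{Pic}
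\DeclareMathOperator{\HH}{HH}

\begin{document}

\title{Quantum groups and cancellation of projective spaces
in semiorthogonal decompositions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ and $Y$ be smooth complex projective varieties. We prove that if the
derived category of $Y$ embeds into that of $X\times\P^n$, then either it embeds
into the derived category of $X$, or $Y\cong Z\times\P^n$ and the derived
category of $Z$ does. More generally, every semiorthogonal decomposition for
$X\times\P^n$ induces $n+1$ semiorthogonal decompositions for $X$. To prove this
we show that all such decompositions are equivariant for the quantum group
$GL_{n+1}$, and specialize at a root of unity. Applications are given to rigid
components, invariant exceptional collections and products of projective spaces.
\end{abstract}

\section*{Introduction.}

Let $X$ be a smooth complex projective variety and $\D(X)$ its bounded derived
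category of coherent sheaves. The category $\D(X\times\P^n)$ is glued from $n+1$
copies of $\D(X)$. We ask whether it can have semiorthogonal components which
do not come from $X$. No general principle forbids this, since the
Jordan--H\"older property fails for derived categories \cite{Ku1,Kr}. For
nontrivial projective bundles new components do occur. The blow-up of $\P^2$ in
a point is a $\P^1$-bundle over $\P^1$, and by a theorem of D.\,Orlov \cite{Or2}
every proper dg category with a full exceptional collection embeds into the
derived category of a tower of projective bundles.

For components that are derived categories of varieties we give a complete
answer (theorem~\ref{thY}).

\medskip
\emph{The category $\D(Y)$ embeds into $\D(X\times\P^n)$ if and only if either
$\D(Y)$ embeds into $\D(X)$, or $Y\cong Z\times\P^n$ and $\D(Z)$ embeds into
$\D(X)$.}
\medskip

This follows from a result about arbitrary decompositions
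(theorem~\ref{main}). To every admissible subcategory
$\AA\subset\D(X\times\P^n)$ we attach an admissible subcategory $\AA^\circ$ in the
\emph{orthogonal} sum of $n+1$ copies of $\D(X)$, so that
$$\D(X\times\P^n)=\langle\AA_1,\dots,\AA_m\rangle\quad\text{implies}\quad
\D(X)^{\oplus(n+1)}=\langle\AA_1^\circ,\dots,\AA_m^\circ\rangle .$$
If $GL_{n+1}$ acts trivially on $\AA$, in the sense of definition~\ref{inert},
then $\AA^\circ$ is equivalent to $\AA$. For instance, an admissible subcategory
with $\HH^0=\C$ and $\HH^1=0$ always embeds into $\D(X)$.

Our starting point is the work of A.\,Elagin \cite{El1}. He showed that an
exceptional sheaf preserved by an algebraic group is equivariant up to a
cocycle, and that an invariant full exceptional collection gives a decomposition
of the equivariant derived category. In \cite{El3} this was extended to
invariant semiorthogonal decompositions. For a connected group the invariance is
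automatic \cite{Po,KO}. We prove that on $X\times\P^n$ the same mechanism works
for a quantum group. The quantum $GL_{n+1}$ acts on a quantum projective space,
but torus-equivariant sheaves on the quantum and on the ordinary projective
space form the same category. (This is a twist in the sense of \cite{Zh}; it is
also the reason why the quantum group of R.\,Dipper and S.\,Donkin \cite{DD} acts
on a commutative polynomial ring.) At a suitable root of unity there is a tensor
functor that sends the standard representation to zero. It removes all morphisms
between the $n+1$ copies of $\D(X)$, and it can be applied to any equivariant
decomposition.

The closest earlier idea is due to A.\,Polishchuk \cite{Po}. He evaluated
equivariant K-theory at an element of finite order, so that exceptional bases
become orthonormal, and deduced congruences for ranks of exceptional objects. On
Grothendieck groups our functor is an evaluation of this kind. Results about
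all admissible subcategories of a given variety were obtained by D.\,Pirozhkov.
He classified those of $\P^2$ in \cite{Pi1}, and proved in \cite{Pi2} that
decompositions of $\D(X\times W)$ are linear over $X$ if $X$ is finite over an
abelian variety. We make no assumption on~$X$.

One question is not settled here. We prove that $\AA^\circ=0$ implies
$K_0(\AA)=0$, but we do not prove that it implies $\AA=0$. So the construction may
lose phantoms on which the group acts nontrivially.

There are three sections. The first one collects facts about equivariant objects
and quantum groups, and sets up the categories we use. In the second we prove
equivariance, first for a quantum Borel subgroup and then for the whole quantum
group, and deduce the main theorem. The third contains the geometric
consequences.

\section{Preliminaries: equivariant objects, quantum groups and Beilinson
algebras.}

Varieties are smooth, projective, connected and defined over $\C$. An embedding
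of triangulated categories is an exact fully faithful functor. We write $\Hom^*$
for the sum of $\Hom$ spaces in all degrees. A set of objects generates a
category if no proper thick subcategory contains it. Throughout, $n\ge1$ and
$N=n+1$. We put $V=\C^N$, $G=GL(V)$ and
$\P=\mathrm{Proj}\,\mathrm{Sym}V\cong\P^n$. The group $G$ acts on $X\times\P$
through the second factor.

\paragraph{Equivariant objects.}
Let $G$ act on a variety $W$, with action and projection maps
$a,p\colon G\times W\ra W$. Let $\D^G(W)$ be the bounded derived category of
equivariant coherent sheaves. We use two theorems of Elagin, valid for linearly
reductive groups. First, an object $F\in\D(W)$ with an isomorphism
$p^*F\cong a^*F$ satisfying the cocycle condition comes from $\D^G(W)$, see
\cite{El2}. Second, suppose that the base changes of a semiorthogonal
decomposition of $\D(W)$ along $a$ and $p$ agree. Then the preimages of its
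components form a semiorthogonal decomposition of $\D^G(W)$, see \cite{El3}. The
following consequences are known (cf. \cite{El1,Po,KO}).

\begin{predl}
\label{classical}
1. Every admissible subcategory $\BB\subset\D(W)$ is preserved by all $g\in G$.
Every $F\in\D^G(W)$ fits into a triangle $B\ra F\ra C$ in $\D^G(W)$, where the
underlying objects of $B$ and $C$ lie in $\BB$ and $\BB^\perp$.

2. If $F\in\D(W)$, $\Hom(F,F)=\C$ and $g^*F\cong F$ for all $g\in G$, then $F$
comes from $\D^G(W)$.
\end{predl}

\begin{proof}
1. Let $B_0$ and $C_0$ be generators of $\BB$ and $\BB^\perp$. The inclusion
$g^*\BB\subset\BB$ means that $\Hom^*(g^*B_0,C_0)=0$. Such $g$ form a nonempty open
subset of $G$ closed under multiplication, hence all of $G$. Semiorthogonality
on $G\times W$ can be checked on fibers over $G$, so the two base changes agree.

2. The perfect complex $R\mathcal{H}om(p^*F,a^*F)$, pushed forward to $G$, has
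fibers whose cohomology has constant dimension in each degree. So its cohomology
sheaves are locally free and commute with base change. The sheaf in degree $0$ is a line
bundle, which is trivial as $\Pic G=0$. A generator gives an isomorphism
$p^*F\ra a^*F$, and we normalize it to be the identity over $e\in G$. The defect
of the cocycle condition is an invertible function on $G\times G$, that is,
$c\det(g)^i\det(h)^j$. It equals $1$ if $g=e$ or $h=e$, so it equals $1$.
\end{proof}

\paragraph{Quantum groups.}
Put $R=\C[v^{\pm1}]$. Let $U_R$ be Lusztig's form of the quantized enveloping
algebra of $\mathfrak{sl}_N$, generated by $\mathsf k_i^{\pm1}$ and the divided
powers of $\mathsf e_i$ and $\mathsf f_i$, see \cite{Lu}. The coproduct is given by
$$\Delta\mathsf k_i=\mathsf k_i\otimes\mathsf k_i,\qquad
\Delta\mathsf e_i=\mathsf e_i\otimes1+\mathsf k_i\otimes\mathsf e_i,\qquad
\Delta\mathsf f_i=\mathsf f_i\otimes\mathsf k_i^{-1}+1\otimes\mathsf f_i .$$
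Let $U_R^+$ and $U_R^-$ be the subalgebras generated by the divided powers of the
$\mathsf e_i$ and of the $\mathsf f_i$. Their weight spaces are free $R$-modules of
finite rank. For a commutative $R$-algebra $L$ we get algebras $U_L$ and
$U_L^\pm$.

All modules over these algebras are assumed to be \emph{graded} by the weight
lattice $\Z^N$ of $G$, with the Cartan part acting through the grading in the
standard way. We write $M\sh\beta$ for $M$ with all weights increased by $\beta$.
Three fields will be used as $L$:
\begin{itemize}
\item $\C_1$, the field $\C$ with $v=1$; finite dimensional $U_{\C_1}$-modules are
representations of $G$;
\item $\K=\C((v-1))$;
\item $\C_\zeta$, the field $\C$ with $v=\zeta=e^{\pi i/N}$.
\end{itemize}
In each of them the quantum integers $[1],\dots,[n]$ are nonzero. In $\C_\zeta$
one has $[N]=0$.

Let $V_L$ be the standard module, with basis $x_1,\dots,x_N$, and let
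$\Lambda^iV_L$ be its quantum exterior powers. For a field $L$ let $\TT_L$ be the
category of \emph{tilting modules}. These are direct summands of finite sums of
tensor products of the modules $\Lambda^iV_L$ and of the dual of $\Lambda^NV_L$.
We need the following standard facts.

\begin{predl}
\label{facts}
Let $L$ be one of the three fields.

1. The category $\TT_L$ is closed under duals. The homotopy category $K^b(\TT_L)$
is equivalent to the bounded derived category of finite dimensional
$U_L$-modules, and the Weyl modules form an infinite full exceptional collection
in it.

2. For finite dimensional $U_L$-modules one has
$\Ext^*_{U_L}(M,M')=\Ext^*_{U_L^+}(M,M')$.
\end{predl}

For the first part see \cite{AP,Do}. The second is the usual consequence of
Kempf's vanishing theorem, proved for all values of the parameter in
\cite{Do,RH}. The right-hand side may be computed among all graded modules or
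among locally finite ones, since the injective hulls of simple graded
$U_L^+$-modules are locally finite.

The next lemma is the simplest case of the construction of fusion categories
\cite{AP}.

\begin{lemma}
\label{fusion}
There is a $\C$-linear monoidal functor $s$ from $\TT_{\C_\zeta}$ to finite
dimensional vector spaces, such that $s(\Lambda^iV_{\C_\zeta})=0$ for $0<i<N$.
\end{lemma}

\begin{proof}
Keep only the $\mathfrak{sl}_N$-weights, so that $\Lambda^NV_{\C_\zeta}$ becomes
the unit object. Then factor out the tensor ideal of negligible morphisms. For
$0<i<N$ the module $\Lambda^iV_{\C_\zeta}$ is simple, and its quantum dimension
$[N]\cdots[N-i+1]/[i]\cdots[1]$ vanishes. So it becomes zero. The unit object
survives, and every object of the quotient is a sum of its copies.
\end{proof}

\paragraph{Beilinson algebras.}
The algebra $S_L$ with generators $x_1,\dots,x_N$ and relations $x_ix_j=vx_jx_i$,
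$i<j$, is a $U_L$-module algebra. Let $A_L$ be the algebra with orthogonal
idempotents $1_0,\dots,1_n$ and with $1_tA_L1_r=S_L^{t-r}$. Put $P_r=A_L1_r$. Over
our three fields $[j]!\ne0$ for $j\le n$, so the quantum symmetrizer makes
$S_L^j$ a direct summand of $V_L^{\otimes j}$. Thus $A_L$ is an algebra in
$\TT_L$, and
\begin{equation}
\label{sA}
s(A_{\C_\zeta})=\C^N .
\end{equation}

Fix a variety $X$ and a generator $\GG$ of $\D(X)$. Then $\D(X)$ is the category
of perfect modules over a smooth dg algebra $\Gamma$ with finite dimensional
cohomology (see \cite{Or2}). Let $A=A_{\C_1}$. By Beilinson's theorem \cite{Be},
$\D(X\times\P)$ is the category of perfect $\Gamma\otimes A$-modules, and
$\GG\boxtimes\O(-r)$ corresponds to $\Gamma\otimes P_r$. A module is perfect exactly
when its cohomology is finite dimensional.

Let $\MM_L^0$ be the unbounded derived category of $\Z^N$-graded dg modules over
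$\Gamma\otimes A_L$, where $\Gamma$ has weight zero. Let $\MM_L^+$, $\MM_L^-$ and
$\MM_L$ be the derived categories of such modules with an action of $U_L^+$,
$U_L^-$ and $U_L$ respectively. The action has to commute with the differential
and with $\Gamma$, and the map $A_L\otimes M\ra M$ has to be equivariant. There are
conservative forgetful functors
$$\MM_L\ra\MM_L^\pm\ra\MM_L^0,$$
which we omit from the notation. Objects and triangles of $\D^G(X\times\P)$ give
objects and triangles of $\MM_{\C_1}$.

\begin{lemma}
\label{twist}
The categories of graded dg modules over $\Gamma\otimes A_L$ and over
$\Gamma\otimes A\otimes_\C L$ are isomorphic. The isomorphism does not change
underlying graded complexes, commutes with extension of scalars, and preserves
the modules $\Gamma\otimes P_r$. It commutes with each functor $\sh\beta$ up to
isomorphism.
\end{lemma}

\begin{proof}
On elements of weight $\lambda$ put $y_i=v^{\lambda_1+\dots+\lambda_{i-1}}x_i$. The
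relations $x_ix_j=vx_jx_i$ become $y_iy_j=y_jy_i$. On both sides
$\Gamma\otimes P_r$ is freely generated by an element of weight $0$ at the vertex
$r$. A shift of weights multiplies the $y_i$ by invertible constants $c_i$. This
does not change the isomorphism class of a graded module: multiply the part of
weight $\lambda$ by $\prod c_i^{\lambda_i}$.
\end{proof}

So every $M\in\D^G(X\times\P)$ gives a compact object $M_L=M\otimes L$ of
$\MM_L^0$, and
\begin{equation}
\label{weights}
\Hom^*_{\MM_L^0}(M_L\sh\beta,M'_L)\cong\Hom^*(M,M')_\beta\otimes L .
\end{equation}
On the right stands the weight $\beta$ part of the non-equivariant $\Hom$ space.

\paragraph{The quantum equivariant category.}
Let $L$ be $\K$ or $\C_\zeta$. Consider the dg category formed by the modules
$\Gamma\otimes P_r\otimes T$, $T\in\TT_L$, and their $U_L$-equivariant homomorphisms.
Let $\QQ_L$ be its category of perfect complexes, that is, the idempotent
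completion of the homotopy category of twisted complexes. It has a natural
functor to $\MM_L$, and $\TT_L$ acts on it by tensoring on the right.

\begin{lemma}
\label{recognition}
The functor $\QQ_L\ra\MM_L^+$ is fully faithful. Its image contains every object
$M$ with finite dimensional total cohomology such that each $U_L^+$-module
$1_rH^i(M)$ is the restriction of a $U_L$-module.
\end{lemma}

\begin{proof}
By adjunction,
$$\Hom^*_{\MM_L^+}(\Gamma\otimes P_r\otimes T,\Gamma\otimes P_t\otimes T')=
H^*(\Gamma)\otimes\Ext^*_{U_L^+}(T,S_L^{r-t}\otimes T').$$
By proposition~\ref{facts} the last factor equals
$\Hom_{U_L}(T,S_L^{r-t}\otimes T')$. This proves the first claim, and shows that
the image is a thick subcategory.

For the second claim suppose first that $\Gamma=\C$. Let $H$ be a finite
dimensional $U_L$-module, and let $H_{(r)}$ be $H$ placed at the vertex $r$. The
image contains $P_r\otimes H$ by proposition~\ref{facts}. The kernel of
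$P_r\otimes H\ra H_{(r)}$ is filtered by the modules
$(S_L^{t-r}\otimes H)_{(t)}$, $t>r$. By descending induction on $r$ the image
contains all $H_{(r)}$. The object $M$ is a finite extension of shifts of these.

In general, this argument shows that the image contains the free module
$\Gamma\otimes_\C M$. Since $\Gamma$ is smooth, the bimodule $\Gamma$ lies in the
thick subcategory generated by $\Gamma\otimes\Gamma$. Tensoring with $M$ over
$\Gamma$, we see that $M$ lies in the thick subcategory generated by
$\Gamma\otimes_\C M$.
\end{proof}

From now on we write $\QQ=\QQ_{\C_\zeta}$ and $\TT=\TT_{\C_\zeta}$. There are two
functors
$$\D(X\times\P)\xleftarrow{\ |\cdot|\ }\QQ\xrightarrow{\ s\ }\D(X)^{\oplus N},$$
both induced by dg functors. The first one forgets the action of the quantum
group, applies lemma~\ref{twist} and then forgets the weights. It is
conservative by lemma~\ref{recognition}, and $|M\otimes T|$ is a sum of $\dim T$
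copies of $|M|$. The second one comes from lemma~\ref{fusion}: the monoidal
functor $s$ takes $A_{\C_\zeta}$-modules in $\TT$ to modules over the algebra
(\ref{sA}). It sends $\Gamma\otimes P_r\otimes T$ to $\GG\otimes s(T)$, placed in the
summand number $r$.

\begin{lemma}
\label{inner}
There is an exact bifunctor $[\cdot,\cdot]\colon\QQ^{op}\times\QQ\ra K^b(\TT)$ with
natural isomorphisms
\begin{gather*}
\Hom^*_\QQ(M\otimes T,M')=\Hom^*(T,[M,M']),\qquad [M,M'\otimes T]=[M,M']\otimes T,\\
H^*([M,M'])_\beta=\Hom^*_{\MM^0_{\C_\zeta}}(M\sh\beta,M'),\qquad
H^*(s[M,M'])=\Hom^*(sM,sM').
\end{gather*}
If $H^*([M,M'])$ has no nonzero weights, then both functors $|\cdot|$ and $s$ are
bijective on $\Hom^*_\QQ(M,M')$.
\end{lemma}

\begin{proof}
On generators put
$$[\Gamma\otimes P_r\otimes T,\Gamma\otimes P_t\otimes T']=
\Gamma\otimes T^\vee\otimes S^{r-t}_{\C_\zeta}\otimes T',$$
where $T^\vee\otimes\cdot$ is right adjoint to $T\otimes\cdot$. This is homotopy
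equivalent to a bounded complex over $\TT$, because $H^*(\Gamma)$ is finite
dimensional. Monoidal functors preserve duals, so all four isomorphisms hold for
generators at the level of complexes. They extend to twisted complexes and to
direct summands. The maps induced on $\Hom^*_\QQ(M,M')=\Hom^*(\C,[M,M'])$ by the
forgetful functor and by $s$ are obtained by applying these functors to a
morphism $\C\ra[M,M'][i]$.

Suppose that all weights of $H^*([M,M'])$ are zero. Then its cohomology modules
are trivial. The trivial module is exceptional, so by proposition~\ref{facts} the
complex $[M,M']$ is isomorphic in $K^b(\TT)$ to a sum of shifts of $\C$. For such a
complex both maps are bijective. Finally, by lemma~\ref{twist} the space
$\Hom^*(|M|,|M'|)$ is the sum of the spaces $H^*([M,M'])_\beta$, of which only the
one with $\beta=0$ remains.
\end{proof}

In particular,
\begin{equation}
\label{orth}
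\Hom^*(|M|,|M'|)=0\quad\text{implies}\quad
\Hom^*_\QQ(M,M')=\Hom^*(sM,sM')=0 .
\end{equation}

\section{General theorems.}

We lift objects of $\D(X\times\P)$ to $\QQ$ in two steps. The first step is formal
and works over any $L$. In the second we let the parameter $v$ vary.

\subsection{Case of a Borel subgroup.}

Let $F\in\MM_L^+$, and let $B\ra F\ra C$ be a triangle in $\MM_L^0$. A \emph{lift}
of $C$ is a morphism $F\ra C^+$ in $\MM_L^+$ together with an isomorphism
$\iota\colon C\ra C^+$ in $\MM_L^0$ which commutes with the maps from $F$.

\begin{predl}
\label{borel}
Suppose that $B$ is compact and $\Hom^*(B\sh\beta,C)=0$ for all $\beta\ne0$. Then a
lift exists. Any two lifts are related by an isomorphism in $\MM_L^+$ that
commutes with the maps $\iota$. The same holds for $\MM_L^-$.
\end{predl}

\begin{proof}
Write $\beta>0$ if $\beta$ is a nonzero sum of positive roots. The forgetful
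functor $\MM_L^+\ra\MM_L^0$ has a left adjoint $I$, given by the exact functor
$M\mapsto U_L^+\otimes_LM$. Here $A_L$ acts by
$$a(u\otimes m)=\sum u_{(2)}\otimes(\mathsf S^{-1}(u_{(1)})a)\,m,$$
where $\mathsf S$ is the antipode. If $u$ has weight $\beta$, then $\Delta u$ is
$\mathsf k_\beta\otimes u$ plus terms whose second factor has smaller weight. So the
filtration of $IM$ by the height of $u$ is a filtration by
$\Gamma\otimes A_L$-submodules. It starts with $M$. The other quotients are sums of
modules $M\sh\beta$, $\beta>0$, up to a rescaling of the $x_i$, which is irrelevant
as in lemma~\ref{twist}.

Let $\NN\subset\MM_L^0$ be the localizing subcategory generated by the objects
$B\sh\beta$, $\beta>0$. Then $C\in\NN^\perp$. By the above, $\NN$ contains the cone of
$B\ra IB$ and all objects $I(B\sh\beta)$, $\beta>0$.

Complete the adjoint map $IB\ra F$ to a triangle $IB\ra F\ra C'$ in $\MM_L^+$. The
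octahedral axiom gives a morphism of triangles $(B,F,C)\ra(IB,F,C')$ in $\MM_L^0$,
such that the cone of $C\ra C'$ lies in $\NN$. The objects $I(B\sh\beta)$, $\beta>0$,
are compact in $\MM_L^+$. Bousfield localization \cite{Ne} with respect to them
gives a triangle
$$C''\ra C'\ra C^+$$
in $\MM_L^+$, where $C''$ lies in the localizing subcategory they generate and
$C^+$ is right orthogonal to them. In $\MM_L^0$ we then have $C''\in\NN$ and
$C^+\in\NN^\perp$. The cone of the composition $\iota\colon C\ra C'\ra C^+$ lies
in $\NN\cap\NN^\perp=0$. So $(C^+,\iota)$ is a lift.

Let $(C_1,\iota_1)$ be another lift. The composition $IB\ra F\ra C_1$ is zero by
adjunction, so $F\ra C_1$ extends to a map $f\colon C'\ra C_1$ in $\MM_L^+$. The
composition of $C\ra C'$ with $f$ agrees with $\iota_1$ on $F$. Hence their
difference factors through a map $B[1]\ra C_1$. Take the adjoint map
$IB[1]\ra C_1$, compose it with $C'\ra IB[1]$ and subtract the result from $f$.
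Now $f$ restricts to $\iota_1$ on $C$. Since $C_1\in\NN^\perp$, we have
$\Hom_{\MM_L^+}(C'',C_1)=0$, and $f$ factors through $C^+$. The resulting map
$C^+\ra C_1$ equals $\iota_1\iota^{-1}$ in $\MM_L^0$, so it is an isomorphism.

For $\MM_L^-$ replace the positive roots by the negative ones.
\end{proof}

\subsection{Case of the whole quantum group.}

\begin{predl}
\label{lift}
Let $B\ra F\ra C$ be a triangle in $\D^G(X\times\P)$, where $F$ is $0$ or
$\Gamma\otimes P_r$. Suppose that $G$ acts trivially on $\Hom^*(B,C)$. Then the lift
of $C_{\C_\zeta}$ to $\MM^+_{\C_\zeta}$ belongs to $\QQ$.
\end{predl}

\begin{proof}
For any $L$ the object $F_L$ has its standard $U_L$-action. By (\ref{weights}) the
triangle $B_L\ra F_L\ra C_L$ satisfies the assumptions of proposition~\ref{borel}.
Let $C^+$ and $C^-$ be the two lifts over $R$. Their derived extensions of scalars
$C_L^\pm$ are the lifts over $L$.

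Fix $t$ and $i$, and put $H=1_tH^i(C)\otimes R$. This is a free graded $R$-module
of finite rank, and the lifts give it an action of $U_R^+$ and an action of
$U_R^-$. As all cohomology of $C_R$ is free, the corresponding cohomology module
of $C_L^\pm$ is $H\otimes_RL$. We will show that the two actions on $H$ come from
one action of~$U_R$.

Over $\C_1$ the equivariant object $C$ is itself a lift. By uniqueness, the
$U^+_{\C_1}$-module $H_1=H\otimes_R\C_1$ is the restriction of a representation of
$G$. By proposition~\ref{facts},
$$\Ext^1_{U^+_{\C_1}}(H_1,H_1)=\Ext^1_G(H_1,H_1)=0 .$$
Hence any two graded $U^+$-modules over $\C[[v-1]]$ that are free deformations of
$H_1$ are isomorphic. One such deformation is $H\otimes_R\C[[v-1]]$, another is a
sum of Weyl modules. So the $U_\K^+$-module $H\otimes_R\K$ is the restriction of a
$U_\K$-module.

This holds for all $t$ and $i$. By lemma~\ref{recognition} the morphism
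$F_\K\ra C_\K^+$ comes from $\QQ_\K$, and therefore from a morphism in $\MM_\K$.
Restricting the latter to $U_\K^-$ we get a lift of $C_\K$ to $\MM_\K^-$. By
uniqueness it is isomorphic to $C_\K^-$, by an isomorphism that induces the
identity on $H\otimes_R\K$. So our two actions on $H\otimes_R\K$ are restrictions
of one action of $U_\K$.

The graded submodule $H\subset H\otimes_R\K$ is stable under $U_R^+$ and $U_R^-$.
Hence it is a $U_R$-submodule. It follows that the $U^+_{\C_\zeta}$-module
$H\otimes_R\C_\zeta$ is the restriction of a $U_{\C_\zeta}$-module. A second
application of lemma~\ref{recognition} gives $C^+_{\C_\zeta}\in\QQ$.
\end{proof}

{\bf Remark.} Both Borel subgroups are needed. For a family of $U^+$-modules the
property of being a $U$-module can be lost at special values of $v$, and $\zeta$
could be one of them.

\subsection{Specialization of decompositions.}

\begin{definition}
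\label{inert}
An admissible subcategory $\AA\subset\D(X\times\P)$ is \emph{inert} if it is
generated by an object $E$ which comes from $\D^G(X\times\P)$ and for which $G$ acts
trivially on $\Hom^*(E,E)$.
\end{definition}

For any admissible $\AA\subset\D(X\times\P)$ let
$$\widetilde\AA=\{M\in\QQ\ :\ |M|\in\AA\}.$$
This is a thick subcategory, stable under the action of $\TT$. Let
$\AA^\circ\subset\D(X)^{\oplus N}$ be the thick subcategory generated by
$s(\widetilde\AA)$. Being thick, it is a sum of $N$ subcategories of $\D(X)$.

\begin{theorem}
\label{main}
Let $X$ be a variety and let $\D(X\times\P^n)=\langle\AA_1,\dots,\AA_m\rangle$ be a
semiorthogonal decomposition. Then there is a semiorthogonal decomposition
$$\D(X)^{\oplus(n+1)}=\langle\AA_1^\circ,\dots,\AA_m^\circ\rangle .$$
For admissible subcategories $\AA,\BB\subset\D(X\times\P^n)$ the following holds.

1. If $\Hom^*(\BB,\AA)=0$, then $\Hom^*(\BB^\circ,\AA^\circ)=0$. For any
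automorphism $\gamma$ of $X$ one has $(\gamma^*\AA)^\circ=\gamma^*(\AA^\circ)$.

2. If $\AA$ is inert, then $\AA^\circ$ and $\AA$ are equivalent as dg categories.

3. If $\AA^\circ=0$, then $K_0(\AA)=0$.
\end{theorem}

\begin{proof}
Semiorthogonality of $\AA$ and $\BB$ passes to $\widetilde\AA,\widetilde\BB$ and to
$\AA^\circ,\BB^\circ$ by (\ref{orth}). An automorphism of $X$ is given by an
invertible dg bimodule over $\Gamma$. This bimodule acts on $\QQ$ and commutes
with $|\cdot|$ and $s$. This proves~1.

Let $\BB$ be admissible. By proposition~\ref{classical} there is an equivariant
triangle $B\ra\Gamma\otimes P_r\ra C$ with $B\in\BB$ and $C\in\BB^\perp$. Since
$\Hom^*(B,C)=0$, proposition~\ref{lift} lifts it to $\QQ$. So the subcategory
$\langle\widetilde{\BB^\perp},\widetilde\BB\rangle$ contains $\Gamma\otimes P_r$, and
hence all objects $\Gamma\otimes P_r\otimes T$. In an idempotent complete category,
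a semiorthogonal sequence of thick subcategories spans a thick subcategory.
Therefore $\QQ=\langle\widetilde{\BB^\perp},\widetilde\BB\rangle$. Applying this in
turn to $\BB=\AA_m,\dots,\AA_1$, we obtain
$$\QQ=\langle\widetilde\AA_1,\dots,\widetilde\AA_m\rangle .$$
The objects $s(\Gamma\otimes P_r)$ generate $\D(X)^{\oplus N}$. So the categories
$\AA_i^\circ$ generate it too, and they form a semiorthogonal decomposition.

Let us prove 2. Take $E$ as in definition~\ref{inert} and apply
proposition~\ref{lift} to the triangle $E[-1]\ra0\ra E$. We get an object
$\widetilde E\in\QQ$ with $|\widetilde E|\cong E$. By (\ref{weights}) all weights of
$H^*([\widetilde E,\widetilde E])$ are zero. By lemma~\ref{inner} both maps of dg
algebras
$$\REnd(E)\longleftarrow\Sigma=\REnd(\widetilde E)\longrightarrow
\REnd(s\widetilde E)$$
are quasi-isomorphisms. So $s\widetilde E$ generates a category equivalent to
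$\AA$. It remains to check that the objects $\widetilde E\otimes T$ generate
$\widetilde\AA$.

The complex $[\widetilde E,\widetilde E]$ is a sum of shifts of the unit object. So
the dg functor $\Sigma\otimes\TT\ra\QQ$, $T\mapsto\widetilde E\otimes T$, is fully
faithful by lemma~\ref{inner}. Take $M\in\widetilde\AA$ and consider the module
$T\mapsto R\Hom(\widetilde E\otimes T,M)$ over $\Sigma\otimes\TT$. It is perfect over
$\TT$, as it is represented by $[\widetilde E,M]$. The algebra $\Sigma$ is smooth,
because $\AA$ is admissible in the derived category of a variety (see
\cite{Or2}). So the module is perfect over $\Sigma\otimes\TT$. This gives a triangle
$M'\ra M\ra M''$, where $M'$ lies in the subcategory generated by the objects
$\widetilde E\otimes T$ and $M''$ is right orthogonal to them. Then
$[\widetilde E,M'']=0$, so $|M''|\in\AA\cap\AA^\perp=0$. Hence $M''=0$.

Finally we prove 3. By proposition~\ref{facts}, the products of the $P_r$ with Weyl
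modules give an infinite semiorthogonal decomposition of $\QQ$ into copies of
$\D(X)$. Hence
$$K_0(\QQ)=K_0(X)^{\oplus N}\otimes\Z[\lambda_1,\dots,\lambda_n,\lambda_N^{\pm1}],$$
where $\lambda_i$ is the class of $\Lambda^iV_{\C_\zeta}$. Both $s$ and $|\cdot|$
send $\lambda_N$ to $1$. For $i\le n$ they send $\lambda_i$ to $0$ and to $\binom Ni$
respectively. Put $\lambda_N=1$. The projection onto $\widetilde\AA$ induces an
idempotent $\Z[\lambda_1,\dots,\lambda_n]$-linear operator $\pi$. If $\AA^\circ=0$, its
image lies in the submodule generated by the ideal
$J=(\lambda_1,\dots,\lambda_n)$. Since $\pi=\pi^j$, the same is true for every power
$J^j$. So $\pi=0$. Putting $\lambda_i=\binom Ni$, we see that the projection of
$K_0(X\times\P)$ onto $K_0(\AA)$ is zero.
\end{proof}

\section{Applications.}

To use theorem~\ref{main} one has to recognize inert subcategories. We do this
for derived categories of varieties and for categories without infinitesimal
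automorphisms. Note that if an inert category $\AA$ is not an orthogonal sum of
two nonzero subcategories, then $\AA^\circ$ lies in one copy of $\D(X)$.

\subsection{Derived categories of varieties.}

\begin{lemma}
\label{action}
Let $Y$ be a variety and $\Phi\colon\D(Y)\ra\D(X\times\P)$ an embedding. Then $G$
acts on $Y$ in such a way that $\Phi$ is given by an equivariant kernel. Scalar
matrices act trivially on $Y$, and all orbits have dimension at most $n$.
\end{lemma}

\begin{proof}
By \cite{Or1}, the functor $\Phi$ is given by a kernel $\KK$. It has a right
adjoint $\Phi^!$, and its image is admissible. Put $\Psi_g=\Phi^!g_*\Phi$. The
kernels of these functors are the fibers of a perfect complex $\RR$ on
$G\times Y\times Y$. The image of $\Phi$ is preserved by $G$, by
proposition~\ref{classical}. So the counit
\begin{equation}
\label{counit}
\Phi\Psi_g\ra g_*\Phi
\end{equation}
is an isomorphism of families of kernels over $G$, and
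$\Psi_g\Psi_h\cong\Psi_{gh}$.

We now argue as in R.\,Rouquier's description of the identity component of the
group of autoequivalences \cite{Ro}. To be the structure sheaf of a point is an
open condition, $\Psi_e$ is the identity and $Y$ is proper. So $\Psi_g$ takes
structure sheaves of points to such sheaves for all $g$ near $e$. A neighborhood of $e$
generates $G$ as a semigroup, so this holds for all $g$. Hence $\RR$ is a line
bundle on the graph of a morphism $G\times Y\ra Y$, and this morphism is an action.
The line bundle is trivial, since it is trivial over $e$ and
$\Pic(G\times Y)=\Pic Y$. Thus $\Psi_g=g_*$, and (\ref{counit}) says that $\KK$ is
invariant under the diagonal action. As $\Phi$ is fully faithful,
$\Hom(\KK,\KK)=\HH^0(Y)=\C$. By proposition~\ref{classical} the kernel is
equivariant. Scalars act trivially on $\P$, and so on $Y$.

Let $y\in Y$ and $M=\Phi(\O_y)$. An element $\xi\in\mathrm{Lie}\,G$ gives a
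vector $\xi_y\in T_yY=\Ext^1(M,M)$. By (\ref{counit}), it is the Kodaira--Spencer
class of the family $g_*M$ in the direction $\xi$. So it is the image of an element
of $\HH^1(\P)$ under the algebra homomorphism $\HH^*(\P)\ra\Ext^*(M,M)$. By Bott's
theorem $\HH^j(\P)=H^0(\P,\Lambda^jT_\P)$, which is zero for $j>n$. Hence the
product of any $n+1$ vectors $\xi_y$ vanishes in $\Ext^*(M,M)=\Lambda^*T_yY$. So
these vectors span a space of dimension at most $n$.
\end{proof}

\begin{lemma}
\label{orbits}
Suppose that $PGL(V)$ acts on a variety $Y$ with orbits of dimension at most $n$.
Then either the action is trivial, or $Y\cong Z\times\P^n$, where the action is
trivial on the variety $Z$ and transitive on $\P^n$.
\end{lemma}

\begin{proof}
A flag variety of $PGL(V)$ other than a point has dimension at least $n$, with
equality only for the projective space and its dual. So in a nontrivial
irreducible representation the orbit of a highest weight vector has dimension at
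least $n+1$.

Suppose that $y$ is a fixed point. It has an invariant neighborhood with an
equivariant \'etale map to $T_yY$. Hence the orbits in $T_yY$ have dimension at
most $n$. So $T_yY$ is a trivial representation, and the action on $Y$ is trivial.

Suppose that there are no fixed points. The closure of any orbit contains a
closed orbit, which has dimension at least $n$. So all orbits are closed, and each
is a projective space. For a parabolic subgroup $P$ of codimension $n$ the subset
$PGL(V)\cdot Y^P$ is closed. Such subsets for non-conjugate $P$ are disjoint, and $Y$
is connected. So there is one $P$ for which the proper map
$(Y^P)_{red}\times PGL(V)/P\ra Y$ is bijective. It is an isomorphism since $Y$ is
normal.
\end{proof}

\begin{theorem}
\label{thY}
Let $X$ and $Y$ be varieties. The category $\D(Y)$ embeds into $\D(X\times\P^n)$ if
and only if either $\D(Y)$ embeds into $\D(X)$, or $Y\cong Z\times\P^n$ and $\D(Z)$
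embeds into $\D(X)$.
\end{theorem}

\begin{proof}
The ``if'' part is clear. Let $\Phi$ be an embedding, and consider the action from
lemma~\ref{action}. The functor $\Phi$ takes equivariant objects to equivariant
objects and is $G$-linear on $\Hom$ spaces. If the action on $Y$ is trivial, the
image of $\Phi$ is therefore inert. Otherwise $Y\cong Z\times\P^n$ by
lemma~\ref{orbits}, and each subcategory $\Phi(\D(Z)\boxtimes\O(j))$ is inert for
the same reason. The derived category of a connected variety has no nontrivial
orthogonal decompositions. It remains to apply theorem~\ref{main}.
\end{proof}

The same proof handles whole decompositions.

\begin{theorem}
\label{thlist}
Let $\D(X\times\P^n)=\langle\D(Y_1),\dots,\D(Y_m)\rangle$, where the $Y_i$ are
varieties, none of the form $Z\times\P^n$. Then the set $\{1,\dots,m\}$ splits into
$n+1$ subsets, such that for each subset $\{i_1<\dots<i_k\}$ there is a
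decomposition
$$\D(X)=\langle\D(Y_{i_1}),\dots,\D(Y_{i_k})\rangle .$$
In particular, $\D(X\times\P^n)$ decomposes into derived categories of varieties of
dimension at most $d$ if and only if $\D(X)$ does.
\end{theorem}

\begin{proof}
All components are inert. Sort them by the copy of $\D(X)$ that contains
$\D(Y_i)^\circ$. For the last claim, first replace each component
$\D(Z\times\P^n)$ by $n+1$ copies of $\D(Z)$, as many times as needed.
\end{proof}

\subsection{Rigid components.}

\begin{theorem}
\label{thrigid}
Let $\AA\subset\D(X\times\P^n)$ be an admissible subcategory with $\HH^0(\AA)=\C$
and $\HH^1(\AA)=0$. Then $\AA$ is inert, and it is equivalent as a dg category to an
admissible subcategory of $\D(X)$.
\end{theorem}

\begin{proof}
Put $W=X\times\P$ and let $\KK\in\D(W\times W)$ be the kernel of a projection onto
$\AA$. By \cite{Ku2} we have $\Hom^*(\KK,\KK)=\HH^*(\AA)$. Let $G$ act only on the
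target factor of $W\times W$. Since $\Ext^1(\KK,\KK)=0$, by cohomology and base
change the identity of $\KK$ extends to a family of maps $\KK\ra g^*\KK$ for $g$ near
$e$. On a smaller neighborhood these maps are isomorphisms. The elements $g$ with
$g^*\KK\cong\KK$ form a subgroup, so they form all of $G$. By
proposition~\ref{classical} the kernel is equivariant.

Thus the inclusion $\AA\ra\D(W)$ factors through $\D^G(W)$. For the resulting
equivariant structures all morphisms in $\AA$ are invariant. So $\AA$ is inert. It
has no nontrivial orthogonal decompositions because $\HH^0(\AA)=\C$, and
theorem~\ref{main} applies.
\end{proof}

The assumptions hold, for example, for K3 categories, such as the Kuznetsov
component of a cubic fourfold. The theorem applies also to phantoms with these
Hochschild groups, about which K-theory says nothing.

\subsection{Invariant exceptional collections.}

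The construction of \cite{El1,El3} starts from a full exceptional collection
consisting of blocks, such that the group permutes the objects inside each block.
Let us call such a collection \emph{invariant}. Invariant collections on a
product with $\P^1$ are the input for the recent irrational varieties with full
exceptional collections \cite{LZZ}. The next theorem says that a projective factor
never helps to find one.

\begin{theorem}
\label{thinv}
Let a group $\Pi$ act on a variety $X$ and on $\P^n$. The category
$\D(X\times\P^n)$ has an invariant full exceptional collection for the diagonal
action if and only if $\D(X)$ has an invariant full exceptional collection.
\end{theorem}

\begin{proof}
In one direction, multiply the given collection by $\O,\dots,\O(n)$. Conversely,
let $(E_1,\dots,E_m)$ be an invariant collection on $X\times\P^n$. Each subcategory
$\langle E_i\rangle$ is preserved by $G$. Hence the action of $\Pi$ on the first
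factor alone permutes these subcategories in the same way as the diagonal action.

By theorem~\ref{thrigid} they are inert. So $\langle E_i\rangle^\circ$ is generated
by an exceptional object $E_i^\circ$ in one copy of $\D(X)$. Shift $E_i^\circ$ so that
its lowest nonzero cohomology sheaf is in degree $0$. By theorem~\ref{main}, the
objects $E_i^\circ$ that lie in a fixed copy form a full exceptional collection.
By part 1 of that theorem, objects coming from one block remain orthogonal and
are permuted by $\Pi$.
\end{proof}

\subsection{Products of projective spaces.}

Let $W=\P^{n_1}\times\dots\times\P^{n_k}$. Removing the factors one at a time by
theorems~\ref{thY} and~\ref{thrigid}, we arrive at the derived category of a point.
This gives the following.

\begin{theorem}
1. The derived category of a variety $Y$ embeds into $\D(W)$ if and only if $Y$ is
isomorphic to the product of some of the factors of $W$.

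2. Every admissible subcategory $\AA\subset\D(W)$ with $\HH^0(\AA)=\C$ and
$\HH^1(\AA)=0$ is generated by one exceptional object.
\end{theorem}

{\bf Remark.} Both parts fail for towers of projective bundles. The first fails
for the blow-up of $\P^2$ in a point. For the second, the derived category of a
cubic surface has $\HH^0=\C$ and $\HH^1=0$, and it embeds into the derived category
of such a tower by \cite{Or2}.

\end{document}
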